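\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\adim}{\dim_{\mathrm A}}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dist}{dist}

\title{Furstenberg sets, Assouad dimension and sumsets of scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E\subseteq\R^2$, and suppose that every line in a $t$-dimensional family contains a subset of $E$ of Hausdorff dimension at least $s>0$ and Assouad dimension at most $\alpha$. We prove that
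\[
\dim E\geq s+\min\Bigl\{t,\ \frac{t+s/\alpha}{2},\ 1\Bigr\},
\]
and that this is sharp for all values of the parameters. The case $\alpha=1$ is the Furstenberg set theorem of Ren and Wang, which receives a short new proof. The case $\alpha=s$ shows that Furstenberg sets built from self-similar or Ahlfors regular sets suffer no loss of dimension: $\dim E\geq s+\min\{t,1\}$. We obtain the corresponding sharp theorem for projections, and with it a lower bound for the action of the affine group on the line. The proof rests on an inverse theorem for the entropy of a random point on a random line, which reduces the problem to Mann's theorem on sums of sets of integers.
\end{abstract}

\section{Introduction}

\subsection{Sets with many Cantor sets on lines}

We write $\dim$ for Hausdorff dimension. A set $E\subseteq\R^2$ is an $(s,t)$-Furstenberg set if there is a non-empty family $\mathcal L$ of lines with $\dim\mathcal L\geq t$, such that $\dim(E\cap\ell)\geq s$ for all $\ell\in\mathcal L$. Counting parameters suggests that $\dim E\geq s+\min\{t,1\}$, but arithmetic examples show that this is false \cite{Wolff}. After a long development, in which Bourgain's sum-product and projection theorems \cite{B03,B10} and the work of Orponen and Shmerkin \cite{OS} were decisive, Ren and Wang \cite{RW} found the best general bound: for $s>0$,
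\begin{equation}\label{eq:RW}
\dim E\geq s+\gamma(s,t),\qquad\text{where}\quad
\gamma(\sigma,t)=\min\Bigl\{t,\frac{\sigma+t}{2},1\Bigr\}.
\end{equation}

In the extremal examples the sets $E\cap\ell$ look like intervals over some long ranges of scales, and like points over others. The Cantor sets that arise in dynamics look quite different, and one would like to know what happens for them. The difference is measured by the Assouad dimension $\adim F$. This is the infimum of the $\alpha$ for which there is a $C$ such that, for all $r<R$, the part of $F$ in any $R$-ball can be covered by $C(R/r)^\alpha$ balls of radius $r$. Our main result says that the quantity governing the problem is the \emph{ratio} of the two dimensions.

\begin{theorem}\label{thm:main}
Let $0<s\leq\alpha\leq1$ and $0\leq t\leq2$. Let $E\subseteq\R^2$, and let $\mathcal L$ be a non-empty family of lines with $\dim\mathcal L\geq t$. Suppose that for every $\ell\in\mathcal L$ there is a set $F_\ell\subseteq E\cap\ell$ with $\dim F_\ell\geq s$ and $\adim F_\ell\leq\alpha$. Then
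\[
\dim E\geq s+\gamma(s/\alpha,t).
\]
For all $s,\alpha,t$ there are examples in which equality holds.
\end{theorem}

When $\alpha=1$ the second assumption on $F_\ell$ is empty, and we recover \eqref{eq:RW}. The proof does not use \eqref{eq:RW}, nor any sum-product theorem, projection theorem or Fourier analysis. When $\alpha<1$, that is, for uniformly porous $F_\ell$, the theorem improves \eqref{eq:RW} on the whole range $s<t<2-s$ where improvement is possible. To our knowledge these bounds are new. At the other end, the parameter count becomes correct.

\begin{corollary}\label{cor:regular}
Let $s>0$, and let $\mathcal L\neq\emptyset$ satisfy $\dim\mathcal L\geq t$. Suppose that for each $\ell\in\mathcal L$, the set $E\cap\ell$ contains a set of dimension at least $s$ which is self-similar, or has equal Hausdorff and Assouad dimensions. Then
\[
\dim E\geq s+\min\{t,1\}.
\]
\end{corollary}

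The sets on different lines need not be related in any way. For instance, a planar set containing a similar copy of the middle-third Cantor set in every direction has dimension at least $1+\log2/\log3=1.63\ldots$, which is optimal, while \eqref{eq:RW} gives $1.44\ldots$.

\subsection{Projections and the action of the affine group}

Identify the affine map $\varphi(x)=ax+b$ with the point $(a,b)\in\R^2$. For a set $\Phi$ of such maps and $X\subseteq\R$ write
\[
\Phi.x=\{\varphi(x):\varphi\in\Phi\},\qquad \Phi.X=\bigcup_{x\in X}\Phi.x.
\]
Up to scaling, $\Phi.x$ is the orthogonal projection of $\Phi$ to the line spanned by $(x,1)$. Hochman \cite{H16} showed that $\dim\Phi.X$ exceeds $\dim X$ by a positive amount when $X$ is porous and both sets have positive dimension. Our method gives an explicit bound, in which porosity again enters through the ratio of dimensions.

\begin{theorem}\label{thm:proj}
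Let $\Phi\subseteq\R^2$ be a non-empty Borel set, and let $X\subseteq\R$ satisfy $\dim X>0$. Put $\sigma=\dim X/\adim X$. Then
\[
\dim\Phi.X\ \geq\ \sup_{x\in X}\dim\Phi.x\ \geq\ \gamma(\sigma,\dim\Phi).
\]
\end{theorem}

The bound for the supremum is always sharp, and the bound for $\dim\Phi.X$ is sharp when $\dim\Phi\geq\sigma$. Put differently, if $\dim\Phi.x\leq u<\min\{\dim\Phi,1\}$ for all $x\in X$, then
\[
\dim X\leq\max\{0,\,2u-\dim\Phi\}\cdot\adim X.
\]
Without the last factor this is the exceptional set estimate of \cite{RW}. Stronger projection theorems were known under regularity assumptions on the set being projected, or for the Assouad dimension of the image, by work of Orponen \cite{O21,OAD} and Wu \cite{Wu}. Here the projected set is arbitrary.

The motivation in \cite{H16} included a question of Shmerkin and Keleti: if $Y\subseteq\R$ contains a scaled copy of a Cantor set $K$ centered at every point of $\R$, must $\dim Y=1$? For general $K$ the answer is negative, by examples of M\'ath\'e (see \cite{Keleti}). Now $Y$ lies in a $G_\delta$ set $Y'$ of the same dimension, and $\Phi=\{\varphi:\varphi(K)\subseteq Y'\}$ is a $G_\delta$ set of dimension at least $1$. So when $\dim K>0$, Theorem \ref{thm:proj} gives
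\[
\dim Y\geq\frac12\Bigl(1+\frac{\dim K}{\adim K}\Bigr),
\]
which is $1$ for the middle-third Cantor set.

\subsection{Why sums of scales appear}\label{sub:idea}

This subsection is informal, and nothing later depends on it. Choose a random line $y=\varphi(x)=ax+b$ and a random point $p=(x,y)$ on it, and expand all numbers to $N$ digits. Let $A$ be the set of positions at which $x$ has a random digit when the line is known. Let $B$ be the set of positions at which $a$ has a random digit when the point is known. The principle behind the paper is that
\begin{equation}\label{eq:principle}
H(p)-H(x\mid\varphi)\ \gtrsim\ |(A+B)\cap[0,N]|,
\end{equation}
where entropy is measured in digits.

To see why, reveal $i$ digits of $x$, $j$ digits of $a$, and slightly fewer than $i+j$ digits of the height of the line. This confines a segment of the line to a thin rectangle. In rescaled coordinates on it, the segment has height $w$ and slope $v$, and the point is $(u,w+uv)$. A few digits of $x$ carry a bounded amount of information, so they cannot become more predictable at every step as $j$ increases. Hence for most $j$, the variable $u$ is almost independent of $(v,w)$. In the same way, for most $i$, the variable $v$ is almost independent of $(u,w+uv)$. Together these facts make the law of $w$ almost invariant under translation by $(u-u')(v-v')$. If $i\in A$ and $j\in B$, this translation is not zero, so the digit of the height in position $i+j$ is uniform. The remaining digits of $x$ may destroy this uniformity, but only by revealing an equal amount of information about the line, and that also contributes to the left side of \eqref{eq:principle}.

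Each position in $A$ carries at most $\alpha$ digits of entropy, so $A$ has density at least $s/\alpha$. Mann's theorem then bounds the right side of \eqref{eq:principle}.

The passage from a small increase of entropy to uniformity at typical scales is the idea of Hochman's inverse theorem \cite{H14}, and is related to Bourgain's analysis in \cite{B03}. Comparing the scales at which several sets branch is also central to \cite{B03} and to Orponen's work on the $ABC$ sum-product problem \cite{OABC}. What we add is an inverse theorem in two scale parameters, which needs no independence between the point and the line, and the reduction to Mann's theorem.

\subsection{Organization of the paper}

Section \ref{sec:entropy} fixes notation. Section \ref{sec:inverse} proves the inverse theorem, and Section \ref{sec:collect} turns its conclusion into a lower bound for entropy. Section \ref{sec:mann} gives the form of Mann's theorem that we need. These are combined in Section \ref{sec:discrete} into an estimate at a fixed scale. Section \ref{sec:hausdorff} passes to Hausdorff dimension and gives the examples, and Section \ref{sec:variation} describes a refinement.

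\section{Digits and entropy}\label{sec:entropy}

\subsection{Notation}

Throughout, $M$ is a large integer, and logarithms and entropies are in base $M$. Put $\kappa=\log2$, so that $\kappa\to0$ as $M\to\infty$. Constants implied by $O(\cdot)$ never depend on $M$ or $N$. For $z\in\R$ and $k\in\Z$ let
\[
[z]_k=M^{-k}\lfloor M^kz\rfloor.
\]
The level sets of $[\cdot]_k$ are the level-$k$ intervals, and their products are the level-$k$ cubes.

By a \emph{random pair} $(\varphi,x)$ we mean a random map $\varphi(z)=az+b$ and a random number $x$, with any joint law such that $a,b,x\in[0,1)$. Given $N$, we write
\[
x_i=[x]_i,\qquad a_j=[a]_j,\qquad y=\varphi(x),\qquad y^i=\varphi(x_i),\qquad p=(x_N,[y]_N).
\]
Note that $a_j=0$ for $j\leq0$.

\subsection{Entropy}

We use the standard properties of conditional entropy $H(U\mid V)$, conditional mutual information $I(U;V\mid W)$ and relative entropy $D(\cdot\,\|\,\cdot)$; see \cite{CT}. Three facts will be quoted.

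First, suppose that $Z,Z'$ are bounded and $Z'=Z+c(V)+O(M^{-k})$ for some function $c$. Given $V$, each of $[Z]_k,[Z']_k$ leaves $O(1)$ possibilities for the other, and the same is true at level $k-1$. Therefore
\begin{equation}\label{eq:perturb}
H([Z']_k\mid V,[Z']_{k-1})=H([Z]_k\mid V,[Z]_{k-1})+O(\kappa).
\end{equation}

Second, by the inequalities of Pinsker and Jensen,
\begin{equation}\label{eq:pinsker}
\EE\,\|\law(U\mid V,W)-\law(U\mid W)\|_{TV}\leq\sqrt{I(U;V\mid W)\ln M}.
\end{equation}
Here the total variation distance is the largest discrepancy on an event.

Third, let $\PP'=\PP(\cdot\mid G)$, let $V_0$ be any random variable, and let $V_1,\dots,V_n$ take finitely many values. Write $V_{<i}=(V_0,\dots,V_{i-1})$. The chain rule gives
\begin{equation}\label{eq:KL}
\sum_{i=1}^n\EE' D\bigl(\PP'(V_i\in\cdot\mid V_{<i})\,\big\|\,\PP(V_i\in\cdot\mid V_{<i})\bigr)
\leq D(\PP'\|\PP)=-\log\PP(G).
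\end{equation}

\subsection{Guessing a digit}

For a finite-valued $U$, the probability of guessing $U$ from $V$ is
\[
g(U\mid V)=\EE\max_u\PP(U=u\mid V).
\]
It does not decrease when $V$ is refined. If $W$ takes at most two values for each value of $V$, then $g(U\mid V,W)\leq2g(U\mid V)$. For a random pair and $0\leq i,j<N$ we put
\[
g_i=g(x_{i+1}\mid x_i,\varphi),\qquad g'_j=g(a_{j+1}\mid a_j,p).
\]

\section{An inverse theorem for points on lines}\label{sec:inverse}

\subsection{Almost invariant measures}

Let $T_h$ denote translation by $h$. For probability measures on $\R$ let
\[
d(\lambda,\lambda')=\sup_f\Bigl|\int f\,d\lambda-\int f\,d\lambda'\Bigr|,
\]
the supremum being over $1$-Lipschitz functions $f:\R\to[0,1]$. This metric is translation invariant and is bounded by the total variation distance.

\begin{lemma}\label{lem:flat}
Let $0<\varepsilon<1$ and $M>M(\varepsilon)$. Let $w$ be a bounded random variable with law $\lambda$. If $d(T_h\lambda,\lambda)\leq M^{-6}$ for some $h$ with $M^{-2}\leq|h|\leq1$, then
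\[
H([w]_0\mid[w]_{-3})\geq3-4\varepsilon.
\]
\end{lemma}

\begin{proof}
Call a level-$0$ interval heavy if it has more than an $M^{\varepsilon-3}$ fraction of the mass of the level-$(-3)$ interval containing it. Each level-$(-3)$ interval contains at most $M^{3-\varepsilon}$ heavy intervals. Let $U$ be the union of the heavy intervals, and let $f=\max\{0,1-\dist(\cdot,U)\}$.

Put $n=\lceil M^3/|h|\rceil\leq M^5$. A progression $z,z+h,\dots,z+(n-1)h$ has diameter less than $M^3$, so it meets the open $1$-neighborhoods of at most $3M^{3-\varepsilon}$ heavy intervals. Each of these neighborhoods contains at most $4/|h|$ of its terms. Hence $\frac1n\sum_{l<n}f(z+lh)\leq12M^{-\varepsilon}$ for all $z$. Also $d(T_{lh}\lambda,\lambda)\leq lM^{-6}\leq M^{-1}$ for $l<n$. Therefore
\[
\lambda(U)\leq\int f\,d\lambda\leq12M^{-\varepsilon}+M^{-1}\leq\varepsilon.
\]
Outside $U$, the conditional probability of $[w]_0$ given $[w]_{-3}$ is at most $M^{\varepsilon-3}$. So the entropy is at least $(1-\varepsilon)(3-\varepsilon)$.
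\end{proof}

\subsection{Uniformity at the sum of two scales}

For a random pair define
\[
\Delta(i,j)=3-H\bigl([y^i]_{i+j}\ \big|\ x_i,\ a_j,\ [y^i]_{i+j-3}\bigr)\in[0,3].
\]
This measures how far three consecutive digits of $y^i$ are from being uniform. The next theorem says that for most $(i,j)$, either these digits are nearly uniform, or the next digit of $x$ or of $a$ can be guessed.

\begin{theorem}\label{thm:inverse}
Let $0<\varepsilon<1$, $M>M(\varepsilon)$ and $N>N(M)$. For every random pair there are numbers $e_{ij}\geq0$, $0\leq i,j<N$, such that $\sum_{i,j}e_{ij}\leq\varepsilon N^2$ and
\[
\Delta(i,j)\leq e_{ij}+9g_i+18g'_j\qquad\text{whenever }i+j\leq N.
\]
\end{theorem}

\begin{proof}
It is enough to obtain $\sum e_{ij}\leq5\varepsilon N^2$. Averages below are over $0\leq i,j<N$.

\emph{Step 1: the rectangles.} For $\tau\in[0,M^{15})$, let $\pi_{ij}$ be the probability that $y^i+\tau$ is within $2M^{-i-j}$ of $M^{15-i-j}\Z$. The mean of $\pi_{ij}$ over $\tau$ is $4M^{-15}$. Fix $\tau$ so that the average of $\pi_{ij}$ over $i,j$ is at most $4M^{-15}$. For all $i,j\geq0$ put
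\[
R(i,j)=\bigl(x_i,\ a_j,\ [y^i+\tau]_{i+j-15}\bigr).
\]
Clearly $R(i,j+22)$ determines $R(i,j)$. In the other direction, we have
\begin{equation}\label{eq:shear}
y^{i+22}-a_j(x_{i+22}-x_i)=y^i+(a-a_j)(x_{i+22}-x_i).
\end{equation}
The variable $R(i+22,j)$ confines the left side to an interval of length $M^{-i-j-7}$, and hence confines $y^i+\tau$ to an interval of length $2M^{-i-j}$. So it leaves at most two values for $R(i,j)$, and only one unless this interval meets $M^{15-i-j}\Z$. Consequently
\begin{equation}\label{eq:nested}
H\bigl(R(i,j)\mid R(i+22,j)\bigr)\leq\pi_{ij}.
\end{equation}

\emph{Step 2: two telescoping sums.} Let
\[
\theta_{ij}=I\bigl(x_{i+7};R(i,j+22)\mid R(i,j)\bigr)+I\bigl(a_{j+7};R(i+22,j)\mid R(i,j)\bigr).
\]
The first term equals
\[
H(x_{i+7}\mid R(i,j))-H(x_{i+7}\mid R(i,j+22)).
\]
By \eqref{eq:nested}, the second is at most
\[
H(a_{j+7}\mid R(i,j))-H(a_{j+7}\mid R(i+22,j))+\pi_{ij}.
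\]
All four entropies lie in $[0,7]$. The first difference telescopes in $j$ and the second in $i$. So for large $N$ the average of $\theta_{ij}$ is at most
\[
\frac{2\cdot22\cdot7}{N}+4M^{-15}\leq5M^{-15}.
\]
Put $\eta_{ij}=3\sqrt{\theta_{ij}\ln M}+8M^{-7}$. By concavity of the square root, the average of $\eta_{ij}$ is $O(M^{-7})$.

\emph{Step 3: translation invariance.} Fix $i,j$, and omit them from $R$, $\theta$ and $\eta$. Let
\[
u=M^i(x_{i+7}-x_i),\qquad v=M^j(a_{j+7}-a_j),\qquad w=M^{i+j}y^i,
\]
so that $u,v\in[0,1)$. The variable $R(i,j+22)$ determines $v$, and determines a number $W$ with $|W-w|\leq M^{-7}$. By \eqref{eq:shear}, the variable $R(i+22,j)$ determines $u$, and determines a number $Z$ with $|Z-(w+uv)|\leq3M^{-7}$. Thus $I(u;(v,W)\mid R)\leq\theta$ and $I(v;(u,Z)\mid R)\leq\theta$. By the chain rule, each of
\[
I(u;W\mid R,v),\qquad I(v;Z\mid R,u),\qquad I(u;v\mid R)
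\]
is at most $\theta$. Define the random measures
\[
\lambda_v=\law(w\mid R,v),\qquad \rho_u=\law(w+uv\mid R,u),\qquad \lambda_{u,v}=\law(w\mid R,u,v),
\]
suppressing their dependence on $R$. Applying \eqref{eq:pinsker} to the first two mutual informations gives
\begin{align*}
\EE\,d(\lambda_{u,v},\lambda_v)&\leq\sqrt{\theta\ln M}+2M^{-7},\\
\EE\,d(T_{uv}\lambda_{u,v},\rho_u)&\leq\sqrt{\theta\ln M}+6M^{-7}.
\end{align*}
So $\EE\,d(T_{uv}\lambda_v,\rho_u)\leq2\sqrt{\theta\ln M}+8M^{-7}$. The integrand is a function of $(R,u,v)$ with values in $[0,1]$. By \eqref{eq:pinsker} for the third mutual information, making $u$ and $v$ conditionally independent given $R$ changes its mean by at most $\sqrt{\theta\ln M}$.

From now on, let $u,u',v,v'$ be conditionally independent given $R$, with $u,u'$ having the conditional law of the original $u$, and $v,v'$ that of the original $v$. We have shown that
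\[
\EE\,d(T_{uv}\lambda_v,\rho_u)\leq\eta,
\]
and the same holds with $u'$ in place of $u$, or $v'$ in place of $v$, or both. Eliminating $\rho_u$ and $\rho_{u'}$, we get
\[
\EE\,d(T_{u(v-v')}\lambda_v,\lambda_{v'})\leq2\eta,\qquad
\EE\,d(T_{u'(v-v')}\lambda_v,\lambda_{v'})\leq2\eta.
\]
Therefore, with $h=(u-u')(v-v')$,
\begin{equation}\label{eq:invariance}
\EE\,d(T_h\lambda_v,\lambda_v)\leq4\eta.
\end{equation}

\emph{Step 4: the translation is not too small.} Assume $i+j\leq N$. If $|u-u'|<1/M$, then the first digits of $u$ and $u'$ differ by at most one. Since $R$ is a function of $(x_i,\varphi)$,
\[
\PP(|u-u'|<1/M)\leq3g(x_{i+1}\mid R)\leq3g_i.
\]
Next, $(a_j,p)$ determines $x_i$, and confines $y^i=y-a(x-x_i)$ to an interval of length $M^{-i-j}+2M^{-N}\leq3M^{-i-j}$. So it leaves at most two values for $R$, and
\[
\PP(|v-v'|<1/M)\leq3g(a_{j+1}\mid R)\leq3g(a_{j+1}\mid a_j,p,R)\leq6g'_j.
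\]
By these bounds, \eqref{eq:invariance} and Markov's inequality, Lemma \ref{lem:flat} applies to $\lambda_v$ outside an event of probability $4M^6\eta+3g_i+6g'_j$. As $(R,v)$ determines $(x_i,a_j)$, we conclude that
\[
\Delta(i,j)\leq3-H([w]_0\mid R,v,[w]_{-3})\leq4\varepsilon+12M^6\eta_{ij}+9g_i+18g'_j.
\]
Take $e_{ij}=4\varepsilon+12M^6\eta_{ij}$. Its average is $4\varepsilon+O(1/M)\leq5\varepsilon$.
\end{proof}

\section{Collecting the uniform digits}\label{sec:collect}

Theorem \ref{thm:inverse} finds uniform digits in the numbers $y^i$, for different values of $i$ and under different conditionings. We now show that all of them can be counted together, provided that few values of $i$ are used.

Let $Q$ be a finite-valued function of $\varphi$. For $0\leq i\leq N$ and $1\leq k\leq N$ put
\[
h_i(k)=H\bigl([y^i]_k\ \big|\ Q,\ x_i,\ a_{k-i},\ [y^i]_{k-1}\bigr).
\]

\begin{proposition}\label{prop:collect}
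For every random pair and all $0\leq i_1<\dots<i_r<N$,
\[
H(p\mid Q)-H(x_N\mid\varphi)\geq\sum_{k=1}^N\max_{1\leq l\leq r}h_{i_l}(k)-O(r\kappa N).
\]
\end{proposition}

\begin{proof}
Let $i<i'$. Then
\[
y^{i'}=y^i+a_{k-i}(x_{i'}-x_i)+O(M^{-k}),
\]
and this holds also when $k<i$. Since $a_{k-i}$ determines $a_{k-i'}$, equation \eqref{eq:perturb} gives
\begin{align}
h_{i'}(k)&\geq H\bigl([y^{i'}]_k\mid Q,x_{i'},a_{k-i},[y^{i'}]_{k-1}\bigr)\nonumber\\
&=H\bigl([y^i]_k\mid Q,x_{i'},a_{k-i},[y^i]_{k-1}\bigr)+O(\kappa)\nonumber\\
&=h_i(k)-c_{i,i'}(k)+O(\kappa),\label{eq:step}
\end{align}
where
\[
c_{i,i'}(k)=I\bigl([y^i]_k;x_{i'}\mid Q,x_i,a_{k-i},[y^i]_{k-1}\bigr)\geq0.
\]
The variables $V_k=(a_{k-i},[y^i]_k)$ are functions of $(\varphi,x_i)$, and $V_k$ determines $V_{k-1}$. By the chain rule, $c_{i,i'}(k)\leq I(V_k;x_{i'}\mid Q,x_i,V_{k-1})$, and so
\begin{equation}\label{eq:leak}
\sum_{k=1}^Nc_{i,i'}(k)\leq I(\varphi;x_{i'}\mid Q,x_i).
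\end{equation}

Put $i_{r+1}=N$. For each $k$, iterate \eqref{eq:step} starting from an index $l$ that maximizes $h_{i_l}(k)$. This gives
\[
h_N(k)\geq\max_{l\leq r}h_{i_l}(k)-\sum_{l=1}^rc_{i_l,i_{l+1}}(k)-O(r\kappa).
\]
Now sum over $k$. By \eqref{eq:leak} and the chain rule, the $c$-terms add up to at most
\[
I(\varphi;x_N\mid Q)=H(x_N\mid Q)-H(x_N\mid\varphi).
\]
On the left we have, since $|y-y^N|\leq M^{-N}$,
\[
\sum_{k=1}^Nh_N(k)\leq H([y^N]_N\mid Q,x_N)\leq H(p\mid Q)-H(x_N\mid Q)+O(\kappa).
\]
The terms $H(x_N\mid Q)$ cancel, and the proposition follows.
\end{proof}

\section{Sums of sets of scales}\label{sec:mann}

In this section intervals are intervals of integers. We use two published results.

\medskip
\noindent\textbf{Mann's theorem} \cite{Mann,Dyson}. \emph{Let $U,V$ be sets of non-negative integers containing $0$, and let $0<\rho\leq1$. If $|U\cap[1,n]|+|V\cap[1,n]|\geq\rho n$ for $1\leq n\leq L$, then $|(U+V)\cap[1,L]|\geq\rho L$.}

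\medskip
\noindent\textbf{The removal lemma} \cite{Green}. \emph{For every $\delta>0$ there is an $\eta\in(0,1)$ with the following property. If $A,B,C\subseteq[0,N]$, and $i+j\in C$ for at most $2\eta N^2$ pairs $(i,j)\in A\times B$, then after deleting at most $\delta N$ elements from each set, no such pair remains.}

\medskip
The second statement is obtained by applying the result of \cite{Green} in $\Z/3N\Z$. Together they give a version of Mann's theorem for sums with many representations.

\begin{lemma}\label{lem:popular}
Let $0<\delta<1$, let $\eta=\eta(\delta)$ be as above, and let $\sigma,\beta>\sqrt\delta$. Suppose that $0\leq m\leq N$, and that $A\subseteq[0,N)$ and $B\subseteq[m,N)$ satisfy
\[
|A\cap[0,n)|\geq\sigma n-\delta N\quad(0\leq n\leq N),\qquad
|B\cap[m,m+n)|\geq\beta n\quad(0\leq n\leq N-m).
\]
Let $S$ be the set of $n\leq N$ having at least $\eta N$ representations $n=i+j$ with $(i,j)\in A\times B$. Then
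\[
|S+\{0,1,2\}|\geq\min\{1,\sigma+\beta\}(N-m)-8\sqrt\delta N.
\]
\end{lemma}

\begin{proof}
Apply the removal lemma with $C=[0,N]\setminus S$. We obtain $A'\subseteq A$ and $B'\subseteq B$, each missing at most $\delta N$ elements, such that all but $\delta N$ elements of $(A'+B')\cap[0,N]$ lie in $S$. Put $\sigma'=\sigma-\sqrt\delta$ and $\beta'=\beta-\sqrt\delta$.

Let $i_0\in[0,N]$ minimize $|A'\cap[0,n)|-\sigma'n$. This function vanishes at $0$ and is at least $\sqrt\delta n-2\delta N$, so $i_0\leq2\sqrt\delta N$. In the same way, a minimizer $j_0\in[m,N]$ of $|B'\cap[m,n)|-\beta'(n-m)$ satisfies $j_0\leq m+\sqrt\delta N$. Let
\[
L=N-i_0-j_0\geq N-m-3\sqrt\delta N.
\]
If $L\leq0$ there is nothing to prove. Otherwise, by minimality,
\[
|A'\cap[i_0,i_0+n)|\geq\sigma'n,\qquad|B'\cap[j_0,j_0+n)|\geq\beta'n\qquad(1\leq n\leq L).
\]
In particular $i_0\in A'$ and $j_0\in B'$. Hence the sets
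\[
U=\bigl((A'-i_0)\cap[0,N]\bigr)+\{0,1\},\qquad V=\bigl((B'-j_0)\cap[0,N]\bigr)+\{0,1\}
\]
satisfy the hypothesis of Mann's theorem with $\rho=\min\{1,\sigma'+\beta'\}$. So $A'+B'+\{0,1,2\}$ has at least $\rho L$ elements in $[0,N]$. All but $3\delta N$ of them lie in $S+\{0,1,2\}$, which gives the claim.
\end{proof}

\section{The estimate at a fixed scale}\label{sec:discrete}

Write $\varphi_n=([a]_n,[b]_n)$. In this section all constants and thresholds may depend on $s,\alpha,t$.

\begin{theorem}\label{thm:discrete}
Let $0<s\leq\alpha\leq1$ and $0<t\leq2$. Let $\varepsilon>0$ be small, $M>M(\varepsilon)$ and $N>N(\varepsilon,M)$. Let $\PP$ be the law of a random pair, and suppose that for $0\leq n\leq N$:
\begin{enumerate}
\item[(a)] each value of $\varphi_n$ has probability at most $M^{\varepsilon N-tn}$;
\item[(b)] given $\varphi$, each value of $x_n$ has probability at most $M^{\varepsilon N-sn}$;
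\item[(c)] given $\varphi$ and $x_n$, the variable $x_{n+1}$ takes at most $M^\alpha$ values.
\end{enumerate}
Then every event $G$ with $\PP(G)\geq2^{-N}$ contains an event $G'$ with $\PP(G')\geq8^{-N}$ such that, under $\PP(\cdot\mid G')$,
\[
H(x_N\mid\varphi)\geq(s-2\varepsilon)N
\qquad\text{and}\qquad
H(p)-H(x_N\mid\varphi)\geq\bigl(\gamma(s/\alpha,t)-O(\sqrt\varepsilon)\bigr)N.
\]
\end{theorem}

\begin{proof}
Put $\sigma=s/\alpha$ and $\delta=3\varepsilon/\alpha$, with $\varepsilon$ so small that $\sqrt\delta<\sigma$. Let $\eta=\eta(\delta)$ be as in Lemma \ref{lem:popular}, and let $r=\lceil2/(\varepsilon\eta)\rceil$. None of these depends on $M$. Take $M$, and then $N$, so large that Theorem \ref{thm:inverse} holds with $\varepsilon^2\eta$ in place of $\varepsilon$, and so that
\[
r\kappa\leq\varepsilon,\qquad108\kappa\leq\varepsilon^3\eta.
\]

\emph{Step 1: fixing the branching scales.} To each outcome associate the sets
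\begin{align*}
A&=\{0\leq i<N:\ \PP(x_{i+1}\mid x_i,\varphi)\leq M^{-\varepsilon}\},\\
B&=\{0\leq j<N:\ \PP(a_{j+1}\mid a_j,p)\leq M^{-\varepsilon}\},
\end{align*}
where the conditional probabilities are evaluated at that outcome. There are at most $4^N$ possibilities, so $A$ and $B$ are constant on an event $G'\subseteq G$ with $\PP(G')\geq8^{-N}$. Let $\PP'=\PP(\cdot\mid G')$, so that $D(\PP'\|\PP)\leq3\kappa N\leq\varepsilon N$. From now on all entropies and guessing probabilities refer to $\PP'$.

By (a), (b) and \eqref{eq:KL},
\begin{equation}\label{eq:frostman}
H(\varphi_n)\geq tn-2\varepsilon N,\qquad H(x_n\mid\varphi)\geq sn-2\varepsilon N\qquad(0\leq n\leq N).
\end{equation}
This includes the first assertion. If $i\notin A$, then on $G'$ the variable $x_{i+1}$ takes at most $M^\varepsilon$ values given $(x_i,\varphi)$. Using (c) for $i\in A$, we get $H(x_n\mid\varphi)\leq\alpha|A\cap[0,n)|+\varepsilon N$, and hence
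\begin{equation}\label{eq:A}
|A\cap[0,n)|\geq\sigma n-\delta N.
\end{equation}
The same reasoning, with the trivial bound $M$ in place of (c), gives
\begin{equation}\label{eq:B}
H(a_n\mid p)\leq|B\cap[0,n)|+\varepsilon N.
\end{equation}

Let $i\in A$, and condition on $(x_i,\varphi)$. Let $q$ be the $\PP'$-probability of the most likely value of $x_{i+1}$. Its $\PP$-probability is at most $M^{-\varepsilon}$. Considering just this value and its complement, we see that the relative entropy of the two conditional laws is at least $\varepsilon q-\kappa$. Take expectations, sum over $i\in A$, and use \eqref{eq:KL}. The same argument applies to $B$, and we obtain
\begin{equation}\label{eq:guess}
\sum_{i\in A}g_i\leq\frac{4\kappa N}{\varepsilon},\qquad\sum_{j\in B}g'_j\leq\frac{4\kappa N}{\varepsilon}.
\end{equation}

\emph{Step 2: the coarse scales.} Put
\[
\beta=\max\{0,(t-\sigma)/2\}+2\sqrt\delta,
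\]
and let $m\in[0,N]$ minimize $|B\cap[0,n)|-\beta n$. Then $|B\cap[0,m)|\leq\beta m$, while $B^*=B\cap[m,N)$ satisfies $|B^*\cap[m,m+n)|\geq\beta n$ for $n\leq N-m$.

Let $Q=\varphi_m$. Since $b=y-ax$, the pair $(p,a_m)$ leaves $O(1)$ values for $Q$. By \eqref{eq:frostman} and \eqref{eq:B},
\begin{equation}\label{eq:coarse}
H(p)-H(p\mid Q)=H(Q)-H(Q\mid p)\geq(t-\beta)m-O(\varepsilon N).
\end{equation}

\emph{Step 3: the fine scales.} By \eqref{eq:A}, Lemma \ref{lem:popular} applies to $A$ and $B^*$. Let $S\subseteq[m,N]$ be the set defined there. Consider the pairs $(i,j)\in A\times B^*$ with $i+j\leq N$. By Theorem \ref{thm:inverse} and \eqref{eq:guess}, the sum of $\Delta(i,j)$ over these pairs is at most
\[
\varepsilon^2\eta N^2+108\kappa N^2/\varepsilon\leq2\varepsilon^2\eta N^2.
\]
Call such a pair good if $\Delta(i,j)\leq\varepsilon$. At most $2\varepsilon\eta N^2$ of them are not good. So all but $4\varepsilon N$ elements of $S$ are sums of at least $\eta N/2$ good pairs.

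Choose $i_1,\dots,i_r$ independently and uniformly in $[0,N)$. Each of the elements just described is the sum of a good pair $(i_l,j)$, except with probability $(1-\eta/2)^r\leq\varepsilon$. We can therefore fix $i_1,\dots,i_r$ so that all but $6\varepsilon N$ elements of $S$ have this form.

Let $(i,j)$ be a good pair, and let $k\in\{i+j-2,\,i+j-1,\,i+j\}$ satisfy $k>m$. The entropy in the definition of $\Delta(i,j)$ is a sum of three one-digit entropies, each at most $1$. Hence
\[
H([y^i]_k\mid x_i,a_j,[y^i]_{k-1})\geq1-\varepsilon.
\]
Since $j\geq m$, $k-1\geq m$ and $b=y^i-ax_i$, the conditioning here leaves $O(1)$ values for $Q$. Also, $a_j$ determines $a_{k-i}$. It follows that $h_i(k)\geq1-\varepsilon-O(\kappa)$.

Thus $\max_lh_{i_l}(k)\geq1-O(\varepsilon)$ for all but $18\varepsilon N+3$ elements $k$ of $S-\{0,1,2\}$, which is a translate of $S+\{0,1,2\}$. Apply Proposition \ref{prop:collect} to the distinct $i_l$, arranged in increasing order. With Lemma \ref{lem:popular} this gives
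\begin{equation}\label{eq:fine}
H(p\mid Q)-H(x_N\mid\varphi)\geq\min\{1,\sigma+\beta\}(N-m)-O(\sqrt\varepsilon N).
\end{equation}
By the choice of $\beta$, both $t-\beta$ and $\min\{1,\sigma+\beta\}$ are at least $\gamma(\sigma,t)-2\sqrt\delta$. Adding \eqref{eq:coarse} and \eqref{eq:fine} completes the proof.
\end{proof}

\section{Hausdorff dimension}\label{sec:hausdorff}

Let $\mathcal H^t_\infty$ denote Hausdorff content. We use the usual discrete form of Frostman's lemma. If $Z\subseteq[0,1)^d$ is any set with $\mathcal H^t_\infty(Z)\geq c$, then for each $N$ there is a finitely supported probability measure on $Z$, with at most one atom in each level-$N$ cube, which gives mass $O(M^{-tn}/c)$ to each cube of level $n\leq N$. To obtain it, apply Frostman's lemma \cite[Theorem 8.8]{Mattila} to the union of the closures of the level-$N$ cubes meeting $Z$, and move the mass of each cube to a point of $Z$ in that cube.

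\subsection{The lower bound in Theorem \ref{thm:main}}

We may assume $t>0$. Fix $0<s'<s$ and $0<t'<t$. If $\alpha<1$ fix $\alpha<\alpha'<1$, and otherwise put $\alpha'=1$.

Hausdorff dimension is countably stable, so we may split $\mathcal L$ into countably many parts and keep one of dimension greater than $t'$. After doing so, and after an affine change of coordinates, we can assume the following. The lines are the graphs of the maps in a set $\Phi\subseteq[0,1)^2$. For each $\varphi\in\Phi$ there is a set $X_\varphi\subseteq[0,1)$ with $(x,\varphi(x))\in E$ for all $x\in X_\varphi$. For some $c>0$,
\[
\mathcal H^{t'}_\infty(\Phi)\geq c\qquad\text{and}\qquad\mathcal H^{s'}_\infty(X_\varphi)\geq c\quad\text{for all }\varphi\in\Phi.
\]
Finally, if $\alpha<1$, all the $X_\varphi$ satisfy the covering bound in the definition of Assouad dimension with a common constant and a common exponent less than $\alpha'$. So for large $M$, each level-$n$ interval contains at most $M^{\alpha'}$ level-$(n+1)$ intervals meeting $X_\varphi$. This is trivially true when $\alpha'=1$.

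Let $e>\dim E$. Fix a small $\varepsilon$, then a large $M$, and then a large $N_0$. Cover $E$ by squares of levels at least $N_0$, so that the $e$-th powers of their sides sum to at most $1$. Let $E_N$ be the union of the squares of level $N$, of which there are at most $M^{eN}$. Content is subadditive and $\sum_{N\geq2}N^{-2}<1$. So for each $\varphi$ there is an $N\geq N_0$ for which
\[
X_{\varphi,N}=\{x\in X_\varphi:(x,\varphi(x))\in E_N\}
\]
has $s'$-content at least $c/N^2$. For the same reason, there is one $N\geq N_0$ for which the set $\Phi_N$ of $\varphi$ with this property has $t'$-content at least $c/N^2$.

Choose $\varphi$ according to a discrete Frostman measure on $\Phi_N$, and then $x$ according to one on $X_{\varphi,N}$. For large $N_0$ the constants $O(N^2/c)$ are less than $M^{\varepsilon N}$. So Theorem \ref{thm:discrete} applies, with parameters $s',\alpha',t'$ and with $G$ the whole space. Since $p$ takes at most $M^{eN}$ values,
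\[
eN\geq H(p)\geq\bigl(s'+\gamma(s'/\alpha',t')-O(\sqrt\varepsilon)\bigr)N.
\]
Let $\varepsilon\to0$, and then let $(e,s',\alpha',t')\to(\dim E,s,\alpha,t)$. \qed

\subsection{Proof of Corollary \ref{cor:regular}}

A self-similar set of positive dimension contains strongly separated self-similar sets of nearly the same dimension. Indeed, its box and Hausdorff dimensions agree \cite{Falconer}, so one can take the set generated by a maximal disjoint family of cylinders of a given small size. Strongly separated self-similar sets are Ahlfors regular. Thus in all cases, for $0<\varepsilon<s/2$, each $E\cap\ell$ contains a set $F_\ell$ with $\dim F_\ell=\adim F_\ell\geq s-\varepsilon$.

Divide $[s-\varepsilon,1]$ into finitely many intervals of length at most $\varepsilon$. For one of them, say $[s_1,s_2]$, the lines with $\dim F_\ell\in[s_1,s_2]$ form a non-empty family of dimension at least $t$. Theorem \ref{thm:main} gives $\dim E\geq s_1+\gamma(s_1/s_2,t)$. As $\varepsilon\to0$ we have $s_1/s_2\to1$, and $\gamma(1,t)=\min\{t,1\}$. \qed

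\subsection{Proof of Theorem \ref{thm:proj}}

We may assume $\dim\Phi>0$. Choose $s'<\dim X$, $t'<\dim\Phi$ and $\alpha'$ as before, with $\alpha=\adim X$. After passing to subsets and changing coordinates, we can assume that $X\subseteq[0,1)$ has $s'$-content $c>0$, and that $\Phi\subseteq[0,1)^2$ carries a probability measure $\nu$ with $\nu(B_\rho(\varphi))=O(\rho^{t'})$ for all balls.

Let $e>\sup_{x\in X}\dim\Phi.x$, and fix $\varepsilon,M,N_0$ as before. Covering $\Phi.x$ as we covered $E$, we find for each $x\in X$ an $N\geq N_0$, and a union $Y_x$ of at most $M^{eN}$ level-$N$ intervals, with $\nu\{\varphi:\varphi(x)\in Y_x\}\geq N^{-2}$. One value of $N$ serves for a set of $x$ of $s'$-content at least $c/N^2$. Let $\mu$ be a discrete Frostman measure on this set.

Apply Theorem \ref{thm:discrete} to $\PP=\nu\times\mu$ and the event $G=\{\varphi(x)\in Y_x\}$, whose probability is at least $N^{-2}$. Let $\PP'=\PP(\cdot\mid G')$. Since $\PP$ is a product measure, under $\PP'$ we have $I(x_N;\varphi)\leq D(\PP'\|\PP)\leq3\kappa N\leq\varepsilon N$. Since $x_N$ determines $x$, we also have $H([y]_N\mid x_N)\leq eN$. Therefore
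\[
\bigl(\gamma(s'/\alpha',t')-O(\sqrt\varepsilon)\bigr)N\leq H(p)-H(x_N\mid\varphi)=I(x_N;\varphi)+H([y]_N\mid x_N)\leq(\varepsilon+e)N.
\]
Passing to the limit as before proves the theorem. \qed

\subsection{Sharpness}

The examples are a thinned version of the lattice constructions of Kaufman and Mattila \cite{KM} and Wolff \cite{Wolff}. For $\Lambda\subseteq\mathbb N$ let
\[
D(\Lambda)=\Bigl\{\sum_{n\in\Lambda}\omega_n2^{-n}:\omega_n\in\{0,1\}\Bigr\}.
\]
The Hausdorff dimension of $D(\Lambda)$ is the lower density of $\Lambda$, and its Assouad dimension is at most the upper Banach density of $\Lambda$. Let $n_k=k!$, and for $0\leq\rho\leq1$ put
\[
\Lambda_\rho=\mathbb N\cap\bigcup_k(n_{k-1},\rho n_k],\qquad D_\rho=D(\Lambda_\rho).
\]
Then $\dim D_\rho=\rho$, and every point of $D_\rho$ is within $2^{-n_k}$ of a multiple of $2^{-\lfloor\rho n_k\rfloor}$. Given $s\leq\alpha$, let $\sigma=s/\alpha$ and
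\[
X=D\bigl(\Lambda_\sigma\cap\{\lceil n/\alpha\rceil:n\in\mathbb N\}\bigr).
\]
Then $\dim X=s$ and $\adim X=\alpha$, and $X$ is covered by $O(2^{sn_k})$ intervals of length $2^{-n_k}$. Let
\[
\Phi=\begin{cases}
\{0\}\times D_t&\text{if }t<\sigma,\\
D_{(t-\sigma)/2}\times D_{(t+\sigma)/2}&\text{if }\sigma\leq t\leq2-\sigma,\\
\text{any compact set of dimension }t&\text{if }t>2-\sigma.
\end{cases}
\]
In each case $\dim\Phi=t$. In the middle case, every $ax+b\in\Phi.X$ is within $O(2^{-n_k})$ of a multiple of $2^{-\lfloor(t+\sigma)n_k/2\rfloor}$. So in all three cases $\Phi.X$ is covered by $O(2^{\gamma(\sigma,t)n_k})$ intervals of length $2^{-n_k}$.

It follows that $\dim\Phi.X\leq\gamma(\sigma,t)$, which shows that Theorem \ref{thm:proj} is sharp. (For $t<\sigma$ the example consists of constant maps, which is why we claimed sharpness for $\Phi.X$ only when $t\geq\sigma$. For $t\geq\sigma$ one may add $1$ to all the slopes.) The set $E=X\times\Phi.X$ contains a similar copy of $X$ on the graph of every $\varphi\in\Phi$, and $\dim E\leq s+\gamma(\sigma,t)$. This completes the proof of Theorem \ref{thm:main}. \qed

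\section{A further refinement}\label{sec:variation}

The variables $x$ and $a$ play symmetric roles in Theorem \ref{thm:inverse}, so porosity of the set of directions can be used as well.

\begin{theorem}
In Theorem \ref{thm:main}, suppose also that the set of directions of the lines in $\mathcal L$ has Assouad dimension at most $\omega\in[0,1]$. Then, with $\sigma=s/\alpha$,
\[
\dim E\geq s+\min\Bigl\{t,\ \frac{t+\omega\sigma}{1+\omega},\ 1\Bigr\}.
\]
\end{theorem}

\begin{proof}
After increasing $\omega$ slightly if $\omega<1$, the random pair of Section \ref{sec:hausdorff} has the property that $a_{j+1}$ takes at most $M^\omega$ values given $a_j$. Then \eqref{eq:B} improves to $H(a_n\mid p)\leq\omega|B\cap[0,n)|+\varepsilon N$, so \eqref{eq:coarse} holds with $t-\omega\beta$ in place of $t-\beta$. Take $\beta=\max\{0,(t-\sigma)/(1+\omega)\}+2\sqrt\delta$. Then both $t-\omega\beta$ and $\min\{1,\sigma+\beta\}$ are at least the minimum in the statement, less $2\sqrt\delta$. The rest of the proof is unchanged.
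\end{proof}

All our estimates lose $o(N)$ in entropy, so they say nothing about Lebesgue measure. In particular they do not decide the following question (see \cite{Keleti}), whose analogue for certain random Cantor sets has a positive answer by the maximal theorem of \L aba and Pramanik \cite{LP}.

\begin{problem}
If a Borel set $Y\subseteq\R$ contains a scaled copy of the middle-third Cantor set centered at every point of $\R$, does $Y$ have positive Lebesgue measure?
\end{problem}

\begin{thebibliography}{99}

\bibitem{B03} J. Bourgain. On the Erd\H os--Volkmann and Katz--Tao ring conjectures. \emph{Geom. Funct. Anal.} 13 (2003), 334--365.

\bibitem{B10} J. Bourgain. The discretized sum-product and projection theorems. \emph{J. Anal. Math.} 112 (2010), 193--236.

\bibitem{CT} T. Cover and J. Thomas. \emph{Elements of Information Theory}. Second edition, Wiley, 2006.

\bibitem{Dyson} F. J. Dyson. A theorem on the densities of sets of integers. \emph{J. London Math. Soc.} 20 (1945), 8--14.

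\bibitem{Falconer} K. J. Falconer. Dimensions and measures of quasi self-similar sets. \emph{Proc. Amer. Math. Soc.} 106 (1989), 543--554.

\bibitem{Green} B. Green. A Szemer\'edi-type regularity lemma in abelian groups, with applications. \emph{Geom. Funct. Anal.} 15 (2005), 340--376.

\bibitem{H14} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180 (2014), 773--822.

\bibitem{H16} M. Hochman. Some problems on the boundary of fractal geometry and additive combinatorics. arXiv:1608.02711.

\bibitem{KM} R. Kaufman and P. Mattila. Hausdorff dimension and exceptional sets of linear transformations. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 1 (1975), 387--392.

\bibitem{Keleti} T. Keleti. Small union with large set of centers. arXiv:1701.02762.

\bibitem{LP} I. \L aba and M. Pramanik. Maximal operators and differentiation theorems for sparse sets. \emph{Duke Math. J.} 158 (2011), 347--411.

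\bibitem{Mann} H. B. Mann. A proof of the fundamental theorem on the density of sums of sets of positive integers. \emph{Ann. of Math.} 43 (1942), 523--527.

\bibitem{Mattila} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{O21} T. Orponen. On the Assouad dimension of projections. \emph{Proc. London Math. Soc.} 122 (2021), 317--351.

\bibitem{OABC} T. Orponen. On the discretised $ABC$ sum-product problem. \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem{OAD} T. Orponen. On the projections of Ahlfors regular sets in the plane. Preprint, 2024.

\bibitem{OS} T. Orponen and P. Shmerkin. Projections, Furstenberg sets, and the $ABC$ sum-product problem. arXiv:2301.10199.

\bibitem{RW} K. Ren and H. Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819.

\bibitem{Wolff} T. Wolff. Recent work connected with the Kakeya problem. In \emph{Prospects in Mathematics}, Amer. Math. Soc., 1999, 129--162.

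\bibitem{Wu} M. Wu. Projection theorems with countably many exceptions and applications to the exact overlaps conjecture. Preprint, 2025.

\end{thebibliography}

\end{document}
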